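\documentclass[aps,amsmath,amssymb,twocolumn,longbibliography]{revtex4-2}
\usepackage[utf8]{inputenc}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bx}{\mathbf{x}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\PML}{P_{\mathrm{ML}}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Optimal error suppression for surface codes in almost-linear time with block synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce block synthesis, which assembles a decoding decision from exact probability sums over small blocks of an error hypergraph, and we build from it a decoder named Octans. Consider $O(d)$ rounds of the distance-$d$ surface code with correlated circuit noise, at any fixed error rate below a positive constant. We prove that Octans runs in worst-case time $d^{3+o(1)}$, almost linear in the size of the syndrome, and fails at most $e^{o(d)}$ times as often as the maximum-likelihood decoder. Its asymptotic error-suppression ratio $\Lambda$ is therefore the largest that any decoder can have. The same conclusion holds at every error rate where a finite-Markov-length condition is satisfied. A variant comes within a factor $1+O(1/d)$ of the optimal failure probability in time $e^{o(d)}$. These results are asymptotic, and we make no claim about the code distances of present experiments.
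\end{abstract}

\maketitle

\section{Introduction}
The overhead of fault tolerance is governed by $\Lambda$, the factor by which the logical error rate falls when the code distance $d$ grows by two. This factor depends on the decoder. It is largest for the maximum-likelihood (ML) decoder, which sums the probabilities of all errors in each equivalence class, but no efficient way to do those sums is known for circuit noise. This raises the question of how much of $\Lambda$ must be given up in exchange for speed.

A long line of decoders has improved on matching~\cite{dennis} by using correlations~\cite{fowler}, ensembles~\cite{harmony}, hypergraph optimization~\cite{tesseract,mwpf} and neural networks~\cite{senior}. Our starting point is Jones's matching synthesis~\cite{jones}, which combines the best local pieces of many matchings. The resulting Libra decoder raised $\Lambda$ by about $10\%$ over correlated matching in simulations, and its distance from optimality was left open. More recently, Agia's cluster-swap decoder closed most of the gap between minimum-weight and ML decoding for $5\le d\le15$~\cite{agia}. The evidence of near-optimality in these works is numerical.

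Rigorous results cover other problems. Exact ML decoding is efficient for independent $X$ and $Z$ errors with perfect measurements~\cite{bsv,bazzi}, and is \#P-hard for general Pauli noise~\cite{fischer}. The worm decoder samples the posterior for graph-like models, with a mixing-time bound that is argued, non-rigorously, to be polynomial for typical syndromes~\cite{worm}. On hypergraphs, minimum-weight decoding of topological codes has polynomial-time approximation schemes~\cite{gu,walters}, and it can be done exactly in linear expected time at weak noise~\cite{idls}. Neither guarantee compares the failure probability with that of ML decoding.

This work shows that, at weak but constant noise, none of $\Lambda$ has to be given up. The Octans decoder runs in almost-linear time on every syndrome and has the same error exponent as ML decoding, with correlations and degeneracy included. Hence no decoder, including those above, has a larger asymptotic $\Lambda$. To our knowledge, this was not previously proved for any polynomial-time decoder under correlated circuit noise.

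Several ingredients are borrowed. The shifted dissection and the amortized accounting in Section~\ref{sec:synthesis} follow Arora~\cite{arora}, whose method was applied to minimum-weight decoding in Ref.~\cite{gu}. Building a global sample from local windows parallels Refs.~\cite{brandao,sang}, and the shared-seed coupling is standard~\cite{kleinberg,angel}. Section~\ref{sec:surface} combines the exchange of disagreement clusters~\cite{vdberg,houdayer} with the counting of Ref.~\cite{dumer}. The new parts are the comparison with ML decoding in Proposition~\ref{prop:synthesis} and the guarded sampling of Section~\ref{sec:decoder}, which stays accurate enough on the exponentially rare syndromes that determine $\Lambda$.

\section{Decoding by Maximum Likelihood on a Local Hypergraph}
\label{sec:problem}
We use the notation of Ref.~\cite{jones}. The vertices of a hypergraph are parity checks. Its hyperedges are independent errors, with probabilities $p(e)$ and weights $w(e)=\log[(1-p(e))/p(e)]$. We call this product distribution the \emph{prior}. A configuration $\bx$ is a set of hyperedges. It has a total weight $w(\bx)$, a syndrome $s(\bx)$, and a bit $o(\bx)$ recording whether it flips the logical observable. Both $s$ and $o$ are linear under the symmetric difference $\oplus$.

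The true error $\be$ is drawn from the prior, and a decoder must predict $o(\be)$ from $S=s(\be)$. Let $P(S,a)$ be the probability that $s(\be)=S$ and $o(\be)=a$. The least possible failure probability is
\begin{equation}
 \PML=\sum_S\min\{P(S,0),P(S,1)\}.
\end{equation}
For a decoder with failure probability $P_d$ at distance $d$, we define the asymptotic suppression ratio as $\Lambda=\liminf_{d\to\infty}P_d^{-2/d}$. Using the error rate per round gives the same value.

We consider families of hypergraphs with the following properties. Distances are in the maximum norm, implied constants do not depend on $d$, and $d$ is assumed large throughout.
\begin{enumerate}
\item[(A1)] Vertices and hyperedges have positions in a cube of $\mathbb{Z}^3$ of side $O(d)$, with $O(1)$ of them per site. Each hyperedge is within distance 1 of its vertices.
\item[(A2)] The weights satisfy $0\le w(e)\le O(1)$.
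\item[(A3)] There are $O(1)$ types of vertex. Any two vertices $v,v'$ of one type form the syndrome of some $\bc$ with $o(\bc)=0$ and $|\bc|=O(1+\mathrm{dist}(v,v'))$.
\item[(A4)] Some $\bc$ with $|\bc|=O(d)$ has $s(\bc)=\emptyset$ and $o(\bc)=1$.
\end{enumerate}
Flipping $\bc$ multiplies the probability of a configuration by at most $e^{w(\bc)}$, so
\begin{equation}
 P\big(S\oplus s(\bc),\,a\oplus o(\bc)\big)\le e^{w(\bc)}P(S,a).
 \label{eq:flip}
\end{equation}
With (A2) and (A4), this gives a constant $K$ such that
\begin{equation}
 \PML\ge e^{-Kd}.
 \label{eq:floor}
\end{equation}

One more condition says that errors can be inferred locally. For a region $Q$, write $\bx_Q$ and $S_Q$ for the parts of $\bx$ and $S$ located in $Q$. For a cube $C$ of side $\ell$, let the \emph{window} $C^+$ be the concentric cube of side $3\ell$. With $\bx$ drawn from the prior, define
\begin{align}
 \mu_C&=\text{law of $\bx_C$ given } s(\bx_{C^+}),\\
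 \nu_C&=\text{law of $\bx_C$ given } s(\bx)_{C^+}.
\end{align}
A decoder can evaluate $\nu_C$, whereas $\mu_C$ requires knowing the effect of errors outside the window. A \emph{sub-hypergraph} is obtained by deleting any set of hyperedges and all vertices outside some box. Let $\|\cdot\|$ denote total variation distance.
\begin{enumerate}
\item[(M)] There are constants $\xi$ and $\ell_0$ such that $\E\|\mu_C-\nu_C\|\le e^{-\ell/\xi}$ in every sub-hypergraph, for every cube of side $\ell\ge\ell_0$.
\end{enumerate}
By Pinsker's inequality, (M) follows if the mutual information between $\bx_C$ and $s(\bx_{C^+})$, conditioned on $s(\bx)_{C^+}$, decays exponentially. It is thus a form of finite Markov length~\cite{sang,negari}.

\begin{theorem}
\label{thm:main}
Under (A1)--(A4) and (M), there is a randomized decoder with worst-case running time $d^{3+o(1)}$ and failure probability at most
\begin{equation}
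 \exp\!\left[O\!\left(\frac{d\log\log d}{(\log d)^{1/10}}\right)\right]\PML .
 \label{eq:main}
\end{equation}
In particular, its $\Lambda$ equals that of the ML decoder.
\end{theorem}

Running times count arithmetic operations on real numbers and draws of uniform or exponential variables. Sections~\ref{sec:synthesis} and~\ref{sec:decoder} prove the theorem. Section~\ref{sec:surface} proves all of its hypotheses for the surface code at weak noise.

\section{Block Synthesis}
\label{sec:synthesis}
Block synthesis takes the syndrome $S$ and a configuration $\bg$, called the \emph{guide}, and predicts the observable. The guide may be in the wrong class, and it need not even have syndrome $S$. The procedure is:
\begin{enumerate}
\item cut the hypergraph into small blocks, and read from $\bg$ what crosses each face;
\item allow a small budget of edits to these crossings;
\item choose the edit of highest probability, summing exactly over the errors inside each block; and
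\item take a majority vote over all translations of the cut.
\end{enumerate}

All scales are powers of one parameter. Let $\rho$ be the least power of two with $\rho^{10}\ge\log d$, and set
\begin{equation}
 L=\rho^3,\quad q=\rho^9,\quad R=\rho^{11},\quad h=\rho^{13}.
\end{equation}
Given a constant $c_0$, call a configuration \emph{thin} if it is covered by at most $c_0d/\rho$ cubes of side $\rho$, and also by at most $c_0d/R$ cubes of side $R$. For suitable $c_0$, a string of length $O(d)$ is an example. The budget is $m=c_1d(\log\rho)/\rho$, where the constant $c_1$ is large enough in terms of $c_0$.

\begin{proposition}
\label{prop:synthesis}
Assume (A1)--(A3). Block synthesis runs in time $d^{3+o(1)}$. Let $\bx$ follow the prior, let $S=s(\bx)$, and let $\bg$ depend on $\bx$ in any way. Then the probability that $\bg\oplus\bx$ is thin and the prediction differs from $o(\bx)$ is at most $e^{O(m)}\PML$.
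\end{proposition}

This proposition does not use (M), so it holds at every fixed error rate. The rest of the section defines the procedure and proves the proposition.

\emph{Blocks and edits.}
Choose a power of two $A=O(d)$ such that, after translation, all positions lie in $[1,A-2]^3$. For each \emph{offset} $\omega\in\{0,\dots,A-1\}^3$, start from the root cube $\omega+[-A,A)^3$. Split it repeatedly into eight children until reaching \emph{leaves} of side $L$. A \emph{level-$j$ block} is a cube of side $L_j=2^jL$ in this tree. There are $H=O(\log d)$ levels. Faces of blocks lie halfway between lattice sites.

For each hyperedge and each of its vertices $v$, fix a shortest lattice path from the hyperedge to $v$. For a leaf face $F$, define the \emph{flux} $\phi_F(\bx)$ by adding $\{v\}$ modulo 2 each time such a path from a hyperedge of $\bx$ crosses $F$. The flux is linear in $\bx$. It is a subset of $V_F$, the set of $O(L^2)$ vertices within distance 1 of $F$. On the boundary of the root, $V_F$ is empty. A path crosses the boundary of a leaf $B$ an odd number of times exactly when just one of its ends is in $B$. Hence
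\begin{equation}
 s(\bx_B)=s(\bx)_B\oplus\bigoplus_{F\text{ of }B}\phi_F(\bx).
 \label{eq:flux}
\end{equation}

An \emph{edit} $\lambda$ assigns to each leaf $B$ a bit $\alpha_B$ and, for each of its six faces, a set $\lambda_{B,F}\subseteq V_F$. The two leaves sharing a face need not agree. Let $P_B(\sigma,a)$ be the prior probability that the errors in $B$ have syndrome $\sigma$ and observable $a$. The \emph{score} of the edit is
\begin{equation}
 \prod_B P_B\big(\sigma_B,\ o(\bg_B)\oplus\alpha_B\big),
 \label{eq:score}
\end{equation}
where
\begin{equation}
 \sigma_B=S_B\oplus\bigoplus_{F\text{ of }B}\big(\phi_F(\bg)\oplus\lambda_{B,F}\big).
\end{equation}
Its \emph{prediction} is $o(\bg)\oplus\bigoplus_B\alpha_B$.

Write $\Gamma=\bg\oplus\bx$. The \emph{true edit} $\lambda^*$ has $\lambda^*_{B,F}=\phi_F(\Gamma)$ and $\alpha^*_B=o(\Gamma_B)$. It predicts $o(\bx)$. By Eqn.~(\ref{eq:flux}), its arguments in Eqn.~(\ref{eq:score}) are
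\begin{equation}
 y_B=\big(s(\bx_B),\,o(\bx_B)\big).
 \label{eq:y}
\end{equation}

\emph{Summaries.}
Requiring neighboring blocks to agree exactly would make the search too large, so we compare short summaries instead. For each power of two $u$, tile $\mathbb{Z}^3$ by cubes of side $u$ with a corner at the origin. These \emph{fixed grids} are nested and do not depend on $\omega$. In each grid cube, choose a representative vertex of each type present.

To \emph{round} a vertex set $I$ at resolution $u$, replace each vertex by its representative and cancel pairs. We \emph{charge} $u|I|$ for this. By (A2) and (A3), rounding changes $I$ by the syndrome of a configuration with trivial observable and weight $O(u|I|)$.

Each face of a level-$j$ block other than the root gets a \emph{summary} as follows.
\begin{enumerate}
\item Start from $\lambda_{B,F}$ if the block is a leaf. Otherwise start from the $\oplus$ of the summaries of the four child faces that make up this face.
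\item Round at resolution $\max\{1,L_j/h\}$.
\item If more than $q$ vertices remain, \emph{collapse} them by rounding at resolutions $1,2,4,\dots,L_j$ in turn.
\end{enumerate}
Rounding at resolution $u\le L_j$ keeps each vertex in its fixed-grid cube of side $L_j$. So all vertices involved stay in $O(1)$ such cubes. A collapse therefore leaves $O(1)\le q/2$ vertices, and collapsing $k>q$ vertices is charged at most
\begin{equation}
 \sum_u u\min\{k,O(L_j^3/u^3)\}=O(L_jk^{2/3}),
 \label{eq:collapse}
\end{equation}
as one sees by splitting the sum at $u=L_jk^{-1/3}$. This is $O(L_jq^{-1/3})$ per collapsed vertex. A summary consists of at most $q$ out of $O(h^3)$ representatives. Each face thus has only $e^{O(q\log h)}=d^{o(1)}$ possible summaries.

An edit is \emph{consistent} if sibling blocks that share a face always have the same summary on it. The \emph{cost} of a block is zero if the edit is trivial on it, meaning that all bits are zero and all sets are empty. Otherwise it is the sum of three terms:
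\begin{enumerate}
\item the number 1;
\item the charges for the block's own summaries; and
\item $(\log_2L)\sum_F|\lambda_{B,F}|$ for a leaf, or the total cost of the children for any other block.
\end{enumerate}
We round this sum up to an integer power of $1+1/H$. Over all levels this inflates the cost by less than a factor of 3, and it leaves only $O(\log^2d)$ possible values up to $m$.

An edit is \emph{admissible} if it is consistent and the root has cost at most $m$. Note that admissibility depends on neither $S$ nor $\bg$. For each offset, block synthesis finds an admissible edit of maximum score. It outputs the majority of their predictions.

\begin{lemma}
\label{lem:few}
For each offset there are at most $e^{O(m)}$ admissible edits. Each satisfies $\bigoplus_{B,F}\lambda_{B,F}=s(\bc)$ for some $\bc$ with $o(\bc)=0$ and $w(\bc)=O(m)$.
\end{lemma}
\begin{proof}
The nontrivial blocks form a rooted subtree with at most $m$ nodes, which eight bits per node describe. Each nontrivial leaf needs $O(1)$ more bits, plus $O(\log L)$ bits per listed vertex. The total is $O(m)$ bits.

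Each pair $(B,F)$ off the boundary of the root feeds into exactly one summary that is compared with a sibling's. By consistency, these compared summaries add to $\emptyset$. Their sum differs from $\bigoplus_{B,F}\lambda_{B,F}$ only by the changes made in rounding, whose total charge is at most $m$.
\end{proof}

\begin{lemma}
\label{lem:true}
If $\Gamma$ is thin, the true edit is admissible for more than half of the offsets.
\end{lemma}
\begin{proof}
The two sides of a face start from the same fluxes and process them identically, so $\lambda^*$ is consistent. We bound its average cost over a uniformly random offset.

A nontrivial block is within distance 1 of $\Gamma$. There are $O(d/\rho)$ such blocks on each of the $O(\log\rho)$ levels with $L_j<R$. There are $O(d/R)$ on each of the remaining $O(\rho^{10})$ levels. The total is $O(d(\log\rho)/\rho)$.

The other costs belong to planes. Let $n_\Pi$ count the paths from hyperedges of $\Gamma$ that cross a plane $\Pi$ between two layers of sites. Then $\sum_\Pi n_\Pi=O(|\Gamma|)=O(d\rho^2)$. Fix $\Pi$ and the two components of $\omega$ parallel to it. Over the third component, $\Pi$ carries level-$j$ faces with probability $1/L_j$. Whenever it does, the computation on $\Pi$ up to level $j$ is the same, because rounding uses the fixed grids. We count one side of $\Pi$, since the other is identical.

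The number of vertices held on $\Pi$ starts at no more than $n_\Pi$ and never grows. Listing them at the leaves has average cost at most $n_\Pi(\log_2L)/L$. The roundings in step 2 have average charge at most
\begin{equation}
 n_\Pi\sum_j\frac{\max\{1,L_j/h\}}{L_j}\le n_\Pi\left(\frac2L+\frac Hh\right).
\end{equation}
Let $k_j$ be the number of vertices entering collapses at level $j$, when that level is present. A collapse removes at least half of its input, so $\sum_jk_j\le2n_\Pi$. By Eqn.~(\ref{eq:collapse}), the average charge for collapses is
\begin{equation}
 \sum_j\frac{O(L_jk_jq^{-1/3})}{L_j}=O(n_\Pi q^{-1/3}).
\end{equation}
Each of these three contributions is $O(n_\Pi\rho^{-3}\log\rho)$. Summing over planes, the average cost is $O(d(\log\rho)/\rho)$. Markov's inequality gives the claim for large enough $c_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:synthesis}]
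Suppose that $\Gamma$ is thin and the vote is wrong. By Lemma~\ref{lem:true}, there is an offset at which $\lambda^*$ is admissible but the chosen edit $\lambda$ predicts wrongly. Define
\begin{equation}
 \delta_B=\Big(\bigoplus_F(\lambda_{B,F}\oplus\lambda^*_{B,F}),\ \alpha_B\oplus\alpha^*_B\Big).
\end{equation}
Errors in different leaves are independent, so the vector $y$ of Eqn.~(\ref{eq:y}) has law $\pi(y)=\prod_BP_B(y_B)$. The scores of $\lambda^*$ and $\lambda$ are $\pi(y)$ and $\pi(y\oplus\delta)$. Hence
\begin{equation}
 \pi(y\oplus\delta)\ge\pi(y).
 \label{eq:event}
\end{equation}
By Lemma~\ref{lem:few}, $\delta$ belongs to a set of $e^{O(m)}$ vectors determined by the offset alone. Each vector in this set has $\bigoplus_B\delta_B=(s(\bc),1)$ for some $\bc$ with $o(\bc)=0$ and $w(\bc)=O(m)$.

For a fixed offset and a fixed such $\delta$, Eqn.~(\ref{eq:event}) is an event about $\bx$ that does not involve the guide. Its probability is at most
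\begin{align}
 &\sum_y\min\{\pi(y),\pi(y\oplus\delta)\}\nonumber\\
 &\quad\le\sum_{S,a}\min\{P(S,a),P(S\oplus s(\bc),a\oplus1)\}\nonumber\\
 &\quad\le2e^{w(\bc)}\PML .
 \label{eq:genie}
\end{align}
The first inequality groups the $y$ by the value $(S,a)$ of $\bigoplus_By_B$, and uses that a sum of minima is at most the minimum of the sums. The second is Eqn.~(\ref{eq:flip}). A union bound over $\delta$ and the $A^3$ offsets gives $e^{O(m)}\PML$.

To find the best edits, give each block a table indexed by its six summaries and its cost. An entry stores the best partial score among edits consistent inside the block, together with $\bigoplus\alpha_B$ for one maximizer. A leaf table is filled by enumeration in time $e^{O(L^3)}=d^{o(1)}$. Any other table is filled by trying all $d^{o(1)}$ combinations of entries of its eight children. A table depends on the position and size of its block but not otherwise on the offset. Over all offsets there are only $O(A^3H)$ distinct blocks, so the total time is $d^{3+o(1)}$.
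\end{proof}

\section{Octans decoder}
\label{sec:decoder}
It remains to produce a guide. We cannot expect one close to the true error, since the syndrome leaves a constant density of local ambiguities. However, Proposition~\ref{prop:synthesis} only needs a guide close to \emph{some} exact sample from the posterior, and that sample need only exist in the analysis. This section builds such a guide, assuming (M).

\emph{Shared seeds.}
A \emph{seed} for a finite set consists of independent unit exponential variables $\tau_z$, one per element. To draw from a law $\mu$, select the $z$ that minimizes $\tau_z/\mu(z)$. Two laws $\mu$ and $\nu$ using one seed both select a given $z$ in their common support with probability
\begin{equation}
 \Big[\sum_{z'}\max\Big\{\frac{\mu(z')}{\mu(z)},\frac{\nu(z')}{\nu(z)}\Big\}\Big]^{-1}
 \ge\frac{\min\{\mu(z),\nu(z)\}}{1+\|\mu-\nu\|}.
\end{equation}
Summing over $z$ shows that the draws differ with probability at most $2\|\mu-\nu\|$.

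\emph{Sweeps.}
At scale $\ell$, tile $\mathbb{Z}^3$ by \emph{cells} of side $\ell$ with a corner at the origin. Color the cells by their grid coordinates modulo 5, and visit them one color at a time. Each cell has an independent seed. When $C$ is visited, hyperedges in previously visited cells are \emph{frozen}. Here $\mu_C$ and $\nu_C$ refer to the sub-hypergraph with the frozen hyperedges deleted. We use two kinds of sweep.

A \emph{closed sweep} updates a configuration. At $C$, it redraws the unfrozen hyperedges in $C^+$ from the prior, conditioned on their syndrome staying the same. The part in $C$ has law $\mu_C$ and is drawn first, using the seed of $C$. The remainder is drawn from its conditional law using a second seed of $C$.

An \emph{open sweep} builds a configuration from a syndrome $S$. At $C$, it adds to $S$ the syndrome of everything drawn so far, evaluates $\nu_C$ on the result, and draws the hyperedges in $C$ using the seed of $C$. If the conditioning event is impossible, it draws the empty set.

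\begin{lemma}
\label{lem:sweep}
There is a constant $\gamma>0$ such that the following holds in any sub-hypergraph, for all large $\ell$. Draw $\bx$ from the prior. Run a closed sweep from $\bx$ and an open sweep from $s(\bx)$ with the same seeds. The closed output follows the prior and has syndrome $s(\bx)$. For any $k$ given cells, the two outputs differ on all of them with probability at most $e^{-\gamma\ell k}$. This remains true if $\nu_C$ is replaced by a law that depends on the same data and is within $e^{-\ell}$ of it on average.
\end{lemma}
\begin{proof}
Each closed step is a conditional resampling, so it preserves the prior and the syndrome. Say that $C$ \emph{splits} if its seed selects different values from $\mu_C$ and from $\nu_C$ (or its replacement), both evaluated on the current state of the closed sweep. That state follows the prior and is independent of the seed. By (M), $C$ splits with probability at most $2e^{-\ell/\xi}+2e^{-\ell}$.

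A step at $C$ reads data at most two cells away and writes at most one cell away. So steps of the same color do not interact. Suppose the outputs agree on all earlier cells within two cells of $C$. Then the open sweep evaluates $\nu_C$ on the same data as in the definition of a split, and the outputs can differ on $C$ only if $C$ splits.

There are 125 colors, so by induction a difference on $C$ requires a split within 250 cells. It therefore has probability $e^{-\Omega(\ell)}$. Likewise, both outputs on $C$ are determined by $\bx$ and the seeds within 400 cells of $C$. Among any $k$ cells, $\Omega(k)$ are pairwise more than 800 cells apart, and the corresponding events are independent.
\end{proof}

We will need an open sweep at scale $R$, where enumerating a window takes too long. The next lemma reaches error $e^{-t}$ in time $e^{o(t)}$.

\begin{lemma}
\label{lem:sampler}
Consider a sub-hypergraph with at most $N$ hyperedges, where $N\ge2$. Let $t\ge(\log N)^{11}$ exceed a large constant. There is an algorithm with worst-case time $\exp[O(t^{9/10}\log N)]$ that takes a syndrome and outputs a configuration whose law is within $e^{-t}$ of the posterior, on average over the syndrome.
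\end{lemma}
\begin{proof}
Set $\ell=\lceil t^{1/10}\rceil$, $k=\lceil6t/(\gamma\ell)\rceil$ and $T=\lceil2tN^{2k}\rceil$. Ignore cells with no hyperedges, so that at most $N$ remain. Start from the empty configuration and repeat the following $T$ times with fresh seeds.
\begin{enumerate}
\item Run a closed sweep from the current state and an open sweep from $S$, with shared seeds. Keep the closed output if the two differ on at most $k$ cells. Otherwise keep the open output. We call this rule the \emph{guard}.
\item Pick $2k$ cells uniformly with replacement. Redraw their hyperedges from the posterior given $S$ and all other hyperedges. Do nothing if this is impossible.
\end{enumerate}

Compare this with a reference chain that uses the same randomness, starts at the true error, and always keeps the closed output. Its state is always an exact posterior sample. For large $t$ we have $\log N\le\gamma\ell/2$ and $T\le e^t$. By Lemma~\ref{lem:sweep}, in a given round the reference output differs from the open output on more than $k$ cells with probability at most $N^ke^{-\gamma\ell k}\le e^{-3t}$. So this ever happens with probability at most $e^{-2t}$.

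Consider a round where it does not happen. If the chains were equal, they remain equal. In any case, both are within $k$ cells of the open output after step 1, so they differ on at most $2k$ cells. Step 2 picks all of those cells with probability at least $N^{-2k}$. The chains then draw from the same law with the same seed and become equal. Hence they differ at the end with probability at most
\begin{equation}
 e^{-2t}+(1-N^{-2k})^T\le e^{-t}.
\end{equation}

A sweep takes time $N^{O(1)}e^{O(\ell^3)}$ by enumeration. Step 2 involves at most $M=O(k\ell^3)=O(t^{6/5})$ hyperedges. In each direction, set aside two adjacent layers of sites out of every $\lceil M^{1/4}\rceil$. Averaging over translations gives a choice that sets aside $O(M^{3/4})$ of these hyperedges. The rest fall into cubes of $O(M^{3/4})$ hyperedges each, and hyperedges in different cubes share no vertex. For each assignment of the hyperedges set aside, we can therefore sum over each cube separately. This gives an exact draw in time $N^{O(1)}e^{O(M^{3/4})}$. Since $M^{3/4}=O(t^{9/10})$, multiplying by $T$ gives the stated time.
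\end{proof}

The Octans decoder has three steps.
\begin{enumerate}
\item Run an open sweep from $S$ at scale $R$, drawing each cell by Lemma~\ref{lem:sampler} with $t=R$. Call the result $\bff$.
\item At scale $\rho$, with fresh shared seeds, run a closed sweep from $\bff$ to get $\bff'$ and an open sweep from $S$ to get $\bff''$. In each $R$-cell, let $\bg$ copy $\bff'$ if $\bff'$ and $\bff''$ differ on at most $R/\rho$ of its $\rho$-cells. Otherwise let $\bg$ copy $\bff''$.
\item Apply block synthesis to $S$ and $\bg$.
\end{enumerate}

In step 1, $\nu_C$ is a marginal of the posterior of a sub-hypergraph. This sub-hypergraph keeps the vertices in $C^+$ and the unfrozen hyperedges within distance 1 of $C^+$. So Lemma~\ref{lem:sampler} applies with $N=O(R^3)$, and each cell takes time $\exp[O(\rho^{9.9}\log\rho)]=d^{o(1)}$. Step 2 takes time $e^{O(\rho^3)}$ per cell. The whole decoder therefore runs in time $d^{3+o(1)}$.

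\begin{lemma}
\label{lem:guide}
For a suitable $c_0$, the decoder can be coupled to a configuration $\bx$ that follows the prior and has $s(\bx)=S$, so that $\bg\oplus\bx$ is thin except with probability $2e^{-Kd}$.
\end{lemma}
\begin{proof}
For the analysis, we may regard each cell in step 1 as drawn from the sampler's output law by means of a seed. This does not change the joint law of $\be$ and $\bff$. With those seeds, run a closed sweep at scale $R$ from $\be$ to get $\be'$. With the seeds of step 2, run a closed sweep at scale $\rho$ from $\be'$ to get $\bx$. By Lemma~\ref{lem:sweep}, both $\be'$ and $\bx$ follow the prior and have syndrome $S$.

Let $n=O(d^3)$ bound the number of $R$-cells, and note that $\log n=o(R)$ and $\log R=o(\rho)$. Put $J=\lceil2Kd/(\gamma R)\rceil$ and $k=JR/\rho$. Call a $\rho$-cell \emph{marked} if $\bx$ and $\bff''$ differ on it. We exclude two events.

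First, $\bff$ and $\be'$ might differ on $J$ or more $R$-cells. By Lemma~\ref{lem:sweep}, this has probability at most $n^Je^{-\gamma RJ}\le e^{-\gamma RJ/2}\le e^{-Kd}$.

Second, some set of at most $28J$ $R$-cells might contain $k$ marked cells. By the same lemma, this has probability at most
\begin{align}
 n^{28J}\binom{28JR^3}{k}e^{-\gamma\rho k}
 &\le n^{28J}(28eR^3)^ke^{-\gamma RJ}\nonumber\\
 &\le e^{-\gamma RJ/2}\le e^{-Kd}.
\end{align}

Suppose that neither event occurs. The closed sweep at scale $\rho$ has range $O(\rho)<R$, so $\bff'=\bx$ outside at most $27J$ $R$-cells. Fewer than $J$ $R$-cells contain more than $R/\rho$ marked cells. Outside these at most $28J$ exceptional $R$-cells, the rule in step 2 gives $\bg=\bff'=\bx$. Inside them, $\bg$ differs from $\bff''$ on at most $28k$ $\rho$-cells by construction, and $\bff''$ differs from $\bx$ on fewer than $k$. Since $J=O(d/R)$ and $k=O(d/\rho)$, the difference $\bg\oplus\bx$ is thin.
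\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:guide} and Proposition~\ref{prop:synthesis}, the output differs from $o(\bx)$ with probability at most $2e^{-Kd}+e^{O(m)}\PML$. Both $\bx$ and $\be$ follow the prior and have syndrome $S$. So each of $o(\bx)$ and $o(\be)$ differs from the ML prediction with probability $\PML$. Using Eqn.~(\ref{eq:floor}), the failure probability is at most $(4+e^{O(m)})\PML$. Substituting the value of $m$ gives Eqn.~(\ref{eq:main}).
\end{proof}

\section{The surface code under circuit noise}
\label{sec:surface}
Consider a $Z$-basis memory experiment on the rotated surface code with $O(d)$ rounds, in which the measurement qubits are reset every round. The noise has a fixed strength $p>0$. It may be uniform circuit depolarizing noise or the SI-1000 model~\cite{si1000} used in Ref.~\cite{jones}. A weak depolarizing channel is exactly a composition of independent Pauli errors~\cite{chao}, so this is a hypergraph model with every $p(e)=\Theta(p)$. Errors that flip both $X$ and $Z$ checks are kept as single hyperedges.

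Property (A2) is immediate. Property (A1) holds after dividing all coordinates by a constant, since a fault flips only nearby checks in adjacent rounds. A line of $d$ data-qubit $X$ errors gives (A4).

For (A3), the two types are the $X$ and $Z$ checks. Take the observable along a boundary whose data qubits each belong to only one $Z$ check. Any other choice differs by a known function of the syndrome. Vertices of one type are joined in time by flipped check measurements, and in space by data-qubit errors that flip two checks. None of these errors flips the observable. They connect any two vertices $v,v'$ of that type by a path of length $O(1+\mathrm{dist}(v,v'))$.

It remains to prove (M). Define
\begin{equation}
 \beta(e)=2\sqrt{p(e)(1-p(e))},\qquad b=\max_v\sum_{e\ni v}\beta(e).
\end{equation}

\begin{proposition}
\label{prop:mixing}
If (A1) holds and $b$ is at most a constant less than 1, then (M) holds.
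\end{proposition}
\begin{proof}
Passing to a sub-hypergraph does not increase $b$. Fix a cube $C$ of side $\ell$. Draw $\bx$ from the prior, and draw $\bx'$ from the prior conditioned on $s(\bx')_{C^+}=s(\bx)_{C^+}$.

Let $D$ be the set of values on which $\mu_C>\nu_C$. It is determined by $s(\bx_{C^+})$ and $s(\bx)_{C^+}$. Given both of these, $\bx'_C$ has law $\nu_C$. Also $\bx_C$ has law $\mu_C$, because the errors outside $C^+$ are independent of those inside. Hence
\begin{equation}
 \E\|\mu_C-\nu_C\|=\Pr[\bx_C\in D]-\Pr[\bx'_C\in D].
 \label{eq:tv}
\end{equation}

Call a nonempty configuration a \emph{piece} if it has no syndrome in $C^+$ and is minimal with this property. Partition $\bx\oplus\bx'$ into pieces by a fixed rule. A piece can be grown from any one of its hyperedges. At each stage, take the first violated vertex in $C^+$ and add another hyperedge of the piece touching it. By minimality, this stops only when the piece is complete. It follows that pieces are connected. It also follows that the pieces $\bc$ of size $k$ containing a given hyperedge satisfy
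\begin{equation}
 \sum_{\bc}\prod_{e\in\bc}\beta(e)\le b^{k-1}.
 \label{eq:count}
\end{equation}

Let $\mathcal{G}$ be the event that every piece in the partition that meets $C$ has size at most $\ell/2$. On $\mathcal{G}$, these pieces and their vertices lie in $C^+$, so each has empty syndrome. Flip them in both $\bx$ and $\bx'$. This is an involution of $\mathcal{G}$, since it preserves $\bx\oplus\bx'$. It preserves the joint probability, since it exchanges values between the two configurations without changing their syndromes. It also preserves $D$ and exchanges $\bx_C$ with $\bx'_C$. So $\mathcal{G}$ contributes zero to Eqn.~(\ref{eq:tv}).

Now fix a piece $\bc$, and let $w(\bc|\bx)=w(\bx\oplus\bc)-w(\bx)$ be its relative weight~\cite{jones}. If $\bc\subseteq\bx\oplus\bx'$, then $\bx'$ is $e^{-w(\bc|\bx)}$ times as likely as $\bx'\oplus\bc$, which has the same syndrome in $C^+$. Summing over $\bx'$ gives
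\begin{align}
 \Pr[\bc\subseteq\bx\oplus\bx'\mid\bx]&\le\min\{1,e^{-w(\bc|\bx)}\}\nonumber\\
 &\le e^{-w(\bc|\bx)/2}.
\end{align}
The prior average of the right side is $\prod_{e\in\bc}\beta(e)$. By Eqn.~(\ref{eq:count}), $\mathcal{G}$ fails with probability at most $O(\ell^3)\sum_{k>\ell/2}b^{k-1}$. This decays exponentially in $\ell$.
\end{proof}

Each vertex meets $O(1)$ hyperedges, so $b=O(\sqrt p)$ uniformly in $d$. This gives our unconditional result.

\begin{corollary}
\label{cor:surface}
There is a constant $p_0>0$ such that, for every fixed $0<p<p_0$, Octans decodes the circuit-noise surface-code memory in worst-case time $d^{3+o(1)}$ and has the same $\Lambda$ as the ML decoder.
\end{corollary}

The criterion $b<1$ can be read directly from the error hypergraph. As an example, take phenomenological noise with data depolarization $p$, check-measurement error $p$, and a noiseless final round. A vertex meets at most eight data errors with $\beta=2\sqrt{p/3}$ and two measurement errors. So $b\le16\sqrt{p/3}+4\sqrt p$, and the theorem applies for all $p\le0.5\%$.

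Circuit noise has many more hyperedges per vertex, and the criterion is more restrictive. We have not established (M) at the SI-1000 rate $p=2\times10^{-3}$ simulated in Ref.~\cite{jones}.

\section{Interpretation of Octans}
Any approximation to ML decoding faces a mismatch of scales. The weight of an error grows as $d^3$, while the log-likelihoods of the two classes differ by $O(d)$. A small fixed relative error in the former therefore says nothing about the latter. Matching synthesis responds by comparing solutions one cycle at a time, so that their common part cancels~\cite{jones}. Block synthesis does the same for summed probabilities. The guide handles the bulk of the errors, and the approximations are charged only to a thin difference.

The comparison with ML decoding comes from Eqn.~(\ref{eq:genie}). A decoder that is told the flux through every face can only do better than ML, and its task splits into independent blocks. The guide supplies this information with a few mistakes. Since those mistakes can be described in $o(d)$ bits, allowing for all of them costs only a factor $e^{o(d)}$.

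The two scales of the guide keep this description short. At scale $R\gg\log d$, failures are so rare that naming their locations takes $o(d)$ bits. A failed $R$-cell could still be wrong throughout its volume. The guarded sweep at scale $\rho$ confines the damage to $O(d/\rho)$ small cells in total.

\section{Generalizations to other decoding problems}
The proof uses the surface code only through (A1)--(A4) and (M). It needs neither translation invariance nor a bound of two vertices per hyperedge. If the number of rounds is polynomial in $d$, then still $\log A=O(\log d)$. So Eqn.~(\ref{eq:main}) is unchanged and the running time remains polynomial.

With more time, the factor $e^{o(d)}$ can be removed by voting over an ensemble of posterior samples. For comparison, exact summation slice by slice takes time $e^{O(d^2)}$.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:main}, there is a decoder with worst-case time $\exp[O(d^{9/10}\log d)]$ and failure probability $(1+O(1/d))\PML$.
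\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:sampler} to the whole hypergraph with $t=(K+1)d$. Take the majority class of $k=2d^2+1$ independent samples. Replacing them by exact samples changes the failure probability by at most $ke^{-t}\le ke^{-d}\PML$.

For a given syndrome, let $\theta\le1/2$ be the posterior probability of the less likely class, and put $u=1-2\theta$. By the Chernoff bound, exact samples elect that class with probability at most $[4\theta(1-\theta)]^{k/2}$. The excess failure probability over ML is therefore at most
\begin{equation}
 4\theta\,u(1-u^2)^{(k-2)/2}\le\frac{4\theta}{\sqrt{k-2}}.
\end{equation}
The average of $\theta$ over syndromes is $\PML$.
\end{proof}

\section{Discussion}
For the surface code under weak circuit noise, the optimal error exponent is attainable in almost-linear worst-case time. The gains in $\Lambda$ from matching synthesis and its successors therefore meet no asymptotic computational barrier short of the ML value in this regime.

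Octans is not practical as it stands. The parameter $\rho$ grows extremely slowly and the tables are very large, so the bounds take effect only far beyond realistic distances. We have run no simulations, and we do not claim to outperform Libra or the decoder of Ref.~\cite{agia} at the distances they studied. Proposition~\ref{prop:synthesis} accepts a guide from any source, so a simplified block synthesis driven by a heuristic sampler may be worth testing.

Two questions remain open. The first is whether (M) holds all the way to the ML threshold. Related Markov lengths have been found to be finite below threshold and to diverge there~\cite{sang,negari}, but we have no proof for our condition. A proof would extend Corollary~\ref{cor:surface} to the whole decodable phase. The second is whether polynomial time suffices to come within a constant factor of $\PML$.

\end{document}
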